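\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=2cm,bottom=3cm,left=2cm,right=2cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\diag}{diag}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\title{Optimal estimation of sparse tournaments in polynomial time\\ via role extraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the estimation of an $n\times n$ matrix that is monotone along its rows and columns after two unknown permutations. This includes the winning probabilities of a strongly stochastically transitive tournament. With $d\le n$ observations per row, the minimax mean squared error is $1/d$ up to logarithmic factors, whereas the best published polynomial time guarantee is $d^{-5/6}$. A computational barrier has been conjectured for this model. We prove that there is none for sparse data: for all $d\le n^{4/11}$, a polynomial time algorithm attains the minimax rate up to a polylogarithmic factor, both for the matrix and for the ranking. The algorithm groups the nodes into roles. It separates them by means of similarity matrices that count neighbourhood patterns of increasing length and are truncated to a dominant subspace at every step.
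\end{abstract}

\section{Introduction}

Many data sets are directed graphs whose edges record comparisons: a player wins a game, or a customer prefers one product to another. Parametric descriptions of such graphs are often too rigid. A standard alternative is Strong Stochastic Transitivity (SST), which only asks that a better player be at least as likely as a worse one to beat any given opponent \cite{Cha,SBGW}. The matrix $M$ of winning probabilities is then bi-isotonic up to unknown permutations of its rows and columns. The same class describes workers and tasks in crowdsourcing.

Suppose that each entry is observed $\lambda\le1$ times on average. The minimax value of $\E\|\wh M-M\|_F^2$ is $n/\lambda$ for $\lambda\ge 1/n$, up to logarithmic factors \cite{SBGW,MPW}, but the estimators attaining it search over permutations. Ranking by the number of wins gives $n^{3/2}\lambda^{-1/2}$ \cite{CM}. Mao, Pananjady and Wainwright \cite{MPW} obtained $n^{5/4}\lambda^{-3/4}$ by comparing rows on blocks of columns. Liu and Moitra \cite{LM} reached $n^{7/6+o(1)}$ with $n^{o(1)}$ observations of every entry, and Pilliat, Carpentier and Verzelen \cite{PCV24} reached $n^{7/6}\lambda^{-5/6}$ for general $\lambda$. This exceeds the minimax rate by a factor $(n\lambda)^{1/6}$.

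Whether an efficient algorithm can attain the minimax rate is posed as an open problem in \cite{PCV24}, and a statistical--computational gap has been conjectured; see \cite{MPW,GCV} and the survey \cite{CV}. The gap is most often quoted for $\lambda=1$, but both \cite{PCV24} and \cite{GCV} single out the sparse case as the most relevant one. The closest positive results need more structure: one of the two permutations is known \cite{LM,PCV23}, or $M$ takes a bounded number of values \cite{GCV}.

In this paper we solve the problem for all $\lambda\le n^{-7/11}$, with no further assumption on $M$. Theorem \ref{thm:main} gives a polynomial time estimator with
\[
\E\|\wh M-M\|_F^2\le C(\log n)^{39}\,n/\lambda .
\]
We do not settle the problem for denser sampling, and in particular not for $\lambda=1$.

Our method is related to the analysis of role extraction by Barbarino, Noferini and Van Dooren \cite{BNV}, which concerns the Neighbourhood Pattern Similarity of \cite{BVD}. There, nodes are compared through patterns of growing length, the patterns are compressed to a dominant subspace after each extension, and the noisy similarity matrices are compared with noiseless ones. We adopt its terminology and notation, and use a similar scheme with star-shaped patterns in place of walks. In this form it is the iterative projection of moment tensors that Liu and Li \cite{LL} introduced for clustering mixtures. We also borrow the alternation between rows and columns from \cite{MPW}, spectral weights and the comparison of norms for monotone matrices from \cite{LM,PCV23,PCV24}, and cuts at a random radius from \cite{Bar}. Two further facts make these tools sufficient. First, a bi-isotonic matrix is almost constant on the blocks of an approximate role partition. Second, the patterns of a very small group of deviant nodes keep growing in spite of the compression.

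Section \ref{sec:prelim} presents the model and the algorithm. Section \ref{sec:spec} contains the spectral bounds, and Section \ref{sec:error} derives the estimation error from them. Two examples are given in Section \ref{sec:ex}, and Section \ref{sec:end} concludes. The longer proofs are in the appendices.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the Frobenius norm, and $C$ for absolute constants.

\subsection{Bi-isotonic matrices and roles}

\begin{definition}
A matrix $M\in[0,1]^{n\times n}$ is \textbf{permuted bi-isotonic} if there are total orders on its rows and on its columns such that $M_{ij}\le M_{i'j'}$ whenever $i\le i'$ and $j\le j'$.
\end{definition}

Inequalities between indices always refer to these hidden orders. We use the sampling model of \cite{MPW,PCV24}: each entry is observed a Poisson number of times with known mean $\lambda$, and each observation equals $M_{ij}$ plus a centred $1$-subgaussian error whose law depends only on $(i,j)$. All counts and errors are independent.

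Informally, a set of rows forms a role if its members have about the same total weight towards each role of columns, and conversely. For a general matrix this says nothing about single entries. For a bi-isotonic matrix it does, even if some rows and columns are exceptions.

\begin{lemma}\label{lem:block}
Let $a\in P_0\subseteq P$ be rows and $b\in Q_0\subseteq Q$ be columns. Set
\[
A=\max_{i,i'\in P_0}\sum_{j\in Q}|M_{ij}-M_{i'j}|,\qquad
E=\sum_{i\in P\setminus P_0}\sum_{j\in Q}|M_{ij}-M_{aj}|,
\]
and define $A',E'$ by exchanging rows and columns. If $\overline M_{PQ}$ is the mean of $M$ on $P\times Q$, then
\[
\sum_{i\in P,\,j\in Q}(M_{ij}-\overline M_{PQ})^2\le 3\frac{|P|}{|Q|}A^2+3\frac{|Q|}{|P|}A'^2+2E+2E'.
\]
\end{lemma}

The \emph{length} of a set of rows is $\len(P)=\max_{i,i'\in P}\|M_i-M_{i'}\|_1$, where $M_i$ is the $i$-th row. Everything we define or prove for rows applies to columns by transposition.

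\subsection{Neighbourhood profiles}

We fix the parameters
\[
k=\lceil\log_2n\rceil,\quad \mu=\lambda/k^8,\quad N=\mu n,\quad r=2\lceil N^{1/4}\rceil+1,\quad L=k^6,\quad \beta=k^{-8}.
\]
We assume throughout that $n$ exceeds an absolute constant and that $1\le N\le n^{4/11}$. If $n$ is bounded or $N<1$, the zero estimator already has the announced error.

Random thinning splits the data into $k^8$ independent \emph{batches} of intensity $\mu$. We write w.o.p.\ for ``with probability $1-n^{-\omega(1)}$, conditionally on everything computed before''.

Let $\mathcal Q$ be a partition of the columns into $q$ \emph{cells}, each of size at least $1/\mu$, so that $q\le N$. The \emph{profile} of row $i$ is the vector $\theta_i\in\R^q$ given by
\[
\theta_{iQ}=k^{-2}\sqrt{\mu/|Q|}\,\sum_{j\in Q}M_{ij}.
\]
Profiles increase entrywise with $i$, and any two are at distance at most $\sqrt N$. If $h$ lies between $a$ and $i$, monotonicity gives
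\begin{equation}\label{eq:chain}
\|\theta_i-\theta_a\|^2\ge\|\theta_i-\theta_h\|^2+\|\theta_h-\theta_a\|^2,\qquad
\langle\theta_i-\theta_a,\theta_h-\theta_a\rangle\ge\|\theta_h-\theta_a\|^2 .
\end{equation}
A \emph{fresh copy} $\wh\theta_i$ is obtained from an unused batch, by summing the observations in $\{i\}\times Q$ and dividing by $k^2\sqrt{\mu|Q|}$. The errors $\xi_i=\wh\theta_i-\theta_i$ are centred and independent.

\begin{lemma}\label{lem:noise}
We have $\E\xi_i\xi_i^T\preceq I$. For any fixed matrix $B$, w.o.p.\ $\|B\xi_i\|\le\|B\|_F$. The same holds for $|J|^{-1/2}\sum_{i\in J}\xi_i$, where $J$ is any fixed set of rows.
\end{lemma}

We also need the matrix Bernstein inequality.

\begin{theorem}[{\cite[Theorem 1.6]{Tro}}]
Let $Z_i$ be independent centred $d_1\times d_2$ matrices with $\|Z_i\|\le R$. Suppose that $\sum\E Z_iZ_i^T$ and $\sum\E Z_i^TZ_i$ have norm at most $\sigma^2$. Then
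\[
\mathbb P\Big(\Big\|\sum Z_i\Big\|\ge t\Big)\le(d_1+d_2)\exp\Big(-\frac{t^2/2}{\sigma^2+Rt/3}\Big).
\]
\end{theorem}

In our applications $R\ge1$, and the dimensions, the number of terms and $\sigma$ are polynomial in $n$. Hence w.o.p.
\begin{equation}\label{eq:bern}
\Big\|\sum(Z_i-\E Z_i)\Big\|\le C(k\sigma+k^2R).
\end{equation}
For \eqref{eq:bern} the $Z_i$ need not be centred, and it suffices that $\|Z_i\|\le R$ w.o.p. Indeed, truncation and centring only decrease the second moments, and by Cauchy--Schwarz truncation moves the means by $n^{-\omega(1)}$.

\subsection{The similarity matrices $S_l$}

Let $J$ be a set of $g\ge2/\mu$ rows; note that $g\ge N$. Let $c$ be the mean of fresh copies $\wh\theta_i$ over $J$, and put $x_i=\theta_i-c$ and $\wh x_i=\wh\theta_i-c$. A pattern of length $l$ is a list of $l$ column cells, and the tensor $x_i^{\otimes l}$ collects the weights of these patterns at node $i$.

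We compress this tensor one factor at a time. Given matrices $U_1,U_2,\dots$ with at most $r$ orthonormal columns, and vectors $x^1,x^2,\dots\in\R^q$, define $F_0=W_0=1$ and
\begin{equation}\label{eq:rec}
F_l=\beta\,U_l^T(F_{l-1}\otimes x^l),\qquad
W_l=\beta^2\,U_l^T\big(W_{l-1}\otimes(x^l(x^l)^T+k^4I)\big)U_l .
\end{equation}
We write $F_l(x)$ and $W_l(x)$ when all the arguments equal $x$. The vector $F_l$ is multilinear in its arguments, and by induction
\begin{equation}\label{eq:W}
F_lF_l^T\preceq W_l,\qquad \|W_l(x)\|\le\big(\beta^2(\|x\|^2+k^4)\big)^l .
\end{equation}

\medskip\noindent\textbf{Algorithm 1.}
\begin{itemize}
\item Inputs: the rows $J$ and the partition $\mathcal Q$.
\item Output: a non-negative vector $u\in\R^q$ with $\|u\|\le1$.
\item Procedure: compute $c$, set $J_0=J$, and for $l=1,\dots,k$ do the following.
\begin{itemize}
\item For $i\in J_{l-1}$, form $z_i=F_{l-1}(\wh x_i^1,\dots,\wh x_i^{l-1})\otimes\wh x_i^l$ from $l$ fresh copies, and $z_i'$ from $l$ further ones.
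\item Set $S_l=\frac12\sum_{i\in J_{l-1}}(z_iz_i'^T+z_i'z_i^T)$. Let $U_l$ consist of orthonormal eigenvectors for its $r$ largest eigenvalues, or of a full eigenbasis if the dimension is smaller than $r$.
\item With $l$ further fresh copies, set $J_l=\{i\in J_{l-1}:\tr W_l(\wh x_i^1,\dots,\wh x_i^l)\le2r\}$.
\end{itemize}
Call $G=J\setminus J_k$ the set of \emph{flagged} rows. With one more batch, form the matrices $\wh X_J$ and $\wh X_G$ whose rows are the corresponding $\wh x_i$. Let $w_J,w_G$ be leading unit right singular vectors, with $w_G=0$ if $G$ is empty. Put $w_0=(\sqrt{|Q|/n})_{Q\in\mathcal Q}$ and return $u=(|w_J|+|w_G|+w_0)/3$, with entrywise absolute values.
\end{itemize}

The conditional expectation of $S_l$ is
\[
T_l=\sum_{i\in J_{l-1}}\psi_l(x_i)\psi_l(x_i)^T,\qquad \psi_l(x)=F_{l-1}(x)\otimes x .
\]
To see the relation with \cite{BNV}, let $\Phi$ have rows $F_{l-1}(x_i)$ and let $D_Q=\diag(x_{iQ})$. Up to the order of the columns, $T_l$ is the Gram matrix of the compound matrix $[D_Q\Phi]_{Q\in\mathcal Q}$. The matrices $D_Q$ thus take the place of the adjacency matrix and its transpose.

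\subsection{Role extraction and the estimator}

The vector $u$ gives each row a score, which we use to peel rows off the two ends of a cell.

\medskip\noindent\textbf{Algorithm 2.}
\begin{itemize}
\item Inputs: a row cell $P$ and the partition $\mathcal Q$.
\item Output: a partition of $P$ into at most three cells, at most one of which is called \emph{settled}.
\item Procedure: if $|P|<4/\mu$, return $P$ as settled. Otherwise set $J=P$ and $P^+=P^-=\emptyset$, and repeat the following $k^4$ times.
\begin{itemize}
\item Obtain $u$ from Algorithm 1. With fresh copies, compute the scores $\langle u,\wh\theta_i\rangle$ for $i\in J$, and their median $s$.
\item Draw $\tau$ uniformly from $[L,2L]$. Move the rows with score above $s+\tau$ from $J$ to $P^+$, and those with score below $s-\tau$ from $J$ to $P^-$.
\item If one of $P^\pm$ has at least $|P|/4$ rows, stop and return it together with its complement, both unsettled.
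\end{itemize}
If the loop is completed, each of $P^\pm$ that has at least $1/\mu$ rows becomes an unsettled cell. The remaining rows form the settled cell.
\end{itemize}

One iteration moves at most $|P|/2$ rows to either side. It follows that all new cells have size at least $1/\mu$, that an unsettled cell has size at most $3|P|/4$, and that a settled cell has size at least $|P|/2$.

The estimator starts from the trivial partitions $\mathcal P,\mathcal Q$ and performs $5k$ \emph{rounds}. A round applies Algorithm 2 to every row cell using $\mathcal Q$, and to every column cell using $\mathcal P$, and then updates both partitions. A row or column is unsettled in at most $\log_{4/3}n<5k/2$ rounds. Hence for each $(i,j)$ there is a first round in which $i$ and $j$ lie in settled cells $P'$ and $Q'$. We define $\wh M_{ij}$ as the sum of the observations of a fresh batch on $P'\times Q'$, divided by $\mu|P'||Q'|$ and clipped to $[0,1]$.

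Disjoint cells can share batches, so $O(k^7)$ batches suffice. The matrices $S_l$ have size at most $rq$, and the whole computation takes polynomial time.

\section{Spectral Bounds}\label{sec:spec}

We now examine one call of Algorithm 1. For $H\subseteq J$, let $X_H$ be the matrix with rows $x_i$, $i\in H$, and let $\bar\theta$ be the mean profile on $J$. The next lemma contains all the probabilistic information we need about the call.

\begin{lemma}\label{lem:conc}
The following statements hold w.o.p.
\begin{enumerate}
\item[(a)] $\|c-\bar\theta\|\le1$, and $\|\wh X_H-X_H\|\le k^3\sqrt{|H|+N}$ for $H=J,G$.
\item[(b)] Every $i\in J_l$ has $\tr W_l(x_i)\le4r$, and every $i\in G$ has $\|x_i\|^2\ge k^{16}/2$.
\item[(c)] $\|S_l-T_l\|\le C(k\sqrt{rN\nu_l}+k^2rN)$, where $\nu_l=\sum_{i\in J_{l-1}}\|W_{l-1}(x_i)\|(1+\|x_i\|^2)$.
\end{enumerate}
\end{lemma}

The rest of this section is deterministic and assumes (a)--(c).

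\subsection{Separating Directions}

Call $a\in J$ \emph{central} if at least $g/4$ rows of $J$ satisfy $i\le a$, and at least $g/4$ satisfy $i\ge a$. Fix a central row $a$ and write $y_i=\theta_i-\theta_a=x_i-x_a$.

\begin{definition}
The vector $u$ \textbf{separates} at $a$ if $|\langle u,y_i\rangle|\ge\max\{10L,\|y_i\|/k\}$ for some $i\in J$.
\end{definition}

We shall see that separation shrinks the set of profiles, and so cannot happen too often. When it fails, the centre is close to $\theta_a$ and the flagged rows carry little weight.

\begin{lemma}\label{lem:nosep}
Let $Y_H$ be the matrix with rows $y_i$, $i\in H$. For every $H\subseteq J$ we have $\|Y_H\|_F^2\le2k\|Y_H\|^2$. If $u$ does not separate at $a$, then
\[
\|x_a\|\le101L,\qquad \|X_G\|_F^2\le2k^{14}N .
\]
\end{lemma}

\subsection{Dominant Subspaces}

We must also exclude small groups of distant rows that were never flagged. Such a group may be invisible in the leading eigenvector of $S_1$. The next two lemmas show that it nevertheless leaves a trace in the dominant subspace. The first says that the rows near the centre occupy few dimensions.

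\begin{lemma}\label{lem:rank}
Suppose that $\|x_i\|\le t$ for all $i\in H\subseteq J$. The $r$-th largest eigenvalue of $\sum_{i\in H}\psi_l(x_i)\psi_l(x_i)^T$ is at most $8k^2t^2(\beta t)^{2l-2}g/\sqrt N$.
\end{lemma}

\begin{proof}
Let $p=\lceil N^{1/4}\rceil$, so that $r=2p+1$. Cut $H$ into at most $p$ runs of consecutive rows, each of size at most $2g/p$. By \eqref{eq:chain}, the squared diameters of the runs add up to at most $4t^2$. On the ball of radius $t$, the map $\psi_l$ has Lipschitz constant at most $k(\beta t)^{l-1}$. Replace each row by the first one of its run. This approximates the matrix with rows $\psi_l(x_i)$ by a matrix of rank at most $p$, with squared Frobenius error at most $8k^2t^2(\beta t)^{2l-2}g/p$. That error is at least $p$ times the square of the $r$-th singular value.
\end{proof}

The second lemma takes the place of the Davis--Kahan theorem used in \cite{BNV}. It requires no spectral gap and no bound on the size of the low rank term.

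\begin{lemma}\label{lem:keep}
Let $S$ be symmetric with $\|S-B-K\|\le\eta$, where $B,K\succeq0$ and $K$ has rank less than $r$. If $U$ consists of eigenvectors for the $r$ largest eigenvalues of $S$, then $\|U^TBU\|\ge\|B\|/2-\eta$.
\end{lemma}

\begin{proof}
The claim is clear if $U$ is square. Otherwise complete it to an orthogonal matrix $[U\ V]$. The range of $U$ contains a unit vector in the kernel of $K$, so $\|U^TBU\|\ge\lambda_r(S)-\eta$. Since $B\preceq S+\eta I$, we also have $\|V^TBV\|\le\lambda_r(S)+\eta$. Finally $B=B^{1/2}(UU^T+VV^T)B^{1/2}$, whence
\[
\|B\|\le\|U^TBU\|+\|V^TBV\|\le2\|U^TBU\|+2\eta .\qedhere
\]
\end{proof}

Each truncation therefore costs the distant rows a constant factor, while each extension of the patterns gains them a large one. This growth is incompatible with the bound on $\tr W_l$, unless there are very few distant rows.

\begin{theorem}\label{thm:few}
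If $u$ does not separate at a central row $a$, then
\[
\#\{i\in J:\|\theta_i-\theta_a\|>2k^{13}\}\le k^4\Big(\frac nN+\frac g{\sqrt N}\Big).
\]
\end{theorem}

\section{Estimation Error}\label{sec:error}

Let $\mathcal E$ be the event that Lemma \ref{lem:conc} holds in every call, and that every score in Algorithm 2 is within $1$ of $\langle u,\theta_i\rangle$. By Lemma \ref{lem:noise} and a union bound, $\mathbb P(\mathcal E)=1-n^{-\omega(1)}$. On this event the settled cells are approximate roles.

\begin{lemma}\label{lem:settled}
On $\mathcal E$, each settled cell $P'$ contains a row $a$ and a subset $P_0\ni a$ such that
\[
\max_{i\in P_0}\|\theta_i-\theta_a\|\le2k^{13},\qquad
\sum_{i\in P'\setminus P_0}\|M_i-M_a\|_1\le\frac{30k^{12}}{\mu}\big(\len(P')+|P'|\big).
\]
The profiles refer to the column partition at the start of the round.
\end{lemma}

If the cells were intervals of the hidden order, their lengths would add up to at most $n$. Noise makes them overlap, but the random choice of $\tau$ keeps the overlap small.

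\begin{lemma}\label{lem:len}
After every round, $\E\sum_{P\in\mathcal P}\len(P)\le2n$.
\end{lemma}

We can now state and prove the main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $n\ge2$, all $0<\lambda\le n^{-7/11}$ and every permuted bi-isotonic $M$, the polynomial time estimator $\wh M$ satisfies
\[
\E\|\wh M-M\|_F^2\le C(\log n)^{39}\,\frac n\lambda .
\]
\end{theorem}

\begin{proof}
Fix a round. On $\mathcal E$, apply Lemma \ref{lem:block} to each pair $(P',Q')$ of settled cells, with the subsets given by Lemma \ref{lem:settled}. Each old column cell $Q$ contains at most one settled cell $Q'$, and $|Q'|\ge|Q|/2$. If $i_-$ and $i_+$ are the extreme rows of $P_0$, then $M_{i_+}-M_{i_-}$ is non-negative, so
\[
\sum_{Q'}\frac{A_{P'Q'}^2}{|Q'|}\le\frac{2k^4}{\mu}\|\theta_{i_+}-\theta_{i_-}\|^2\le\frac{32k^{30}}\mu .
\]
The terms of Lemma \ref{lem:block} that involve $A$ thus add up to at most $96k^{30}n/\mu$. By Lemmas \ref{lem:settled} and \ref{lem:len}, those that involve $E$ contribute at most $Ck^{12}n/\mu$ in expectation. The terms with $A'$ and $E'$ are symmetric.

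Before clipping, the estimate of $\overline M_{P'Q'}$ is unbiased, with variance at most $C/(\mu|P'||Q'|)$. There are at most $N^2\le n$ blocks, so estimating their means adds at most $Cn/\mu$.

The loss never exceeds $n^2$, so the complement of $\mathcal E$ contributes $o(1)$. Summing over the $5k$ rounds gives $Ck^{31}n/\mu=Ck^{39}n/\lambda$.
\end{proof}

The same rate follows for the ranking loss of \cite{LM,PCV24}. Write $M_\pi$ for the matrix $M$ with its rows listed in the order $\pi$, and let $\pi^*$ be the hidden order.

\begin{corollary}
Under the hypotheses of Theorem \ref{thm:main}, one can compute in polynomial time an order $\wh\pi$ with $\E\|M_{\wh\pi}-M_{\pi^*}\|_F^2\le C(\log n)^{39}n/\lambda$.
\end{corollary}

\begin{proof}
Let $\epsilon=\|\wh M-M\|_F$, and obtain $\widetilde M$ by sorting each column of $\wh M$. Sorting does not increase Euclidean distances, so $\|\widetilde M-M_{\pi^*}\|_F\le\epsilon$. Choose $\wh\pi$ to minimise $\|\wh M_\pi-\widetilde M\|_F^2$, which is a linear assignment problem. Comparison with $\pi^*$ gives $\|\wh M_{\wh\pi}-\widetilde M\|_F\le2\epsilon$. Hence $\|M_{\wh\pi}-M_{\pi^*}\|_F\le4\epsilon$.
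\end{proof}

\begin{remark}
For larger $\lambda$, discarding observations gives the error $n^{18/11}$ up to logarithms. This is no longer minimax, but its exponent is better than that of \cite{PCV24} as long as $n\lambda<n^{24/55}$.
\end{remark}

\section{Examples}\label{sec:ex}

Consider first an SST tournament in which each pair plays a Poisson number of games with mean $2\lambda$. Assign each game at random to one of its two ordered pairs, and simulate fair coins on the diagonal. This produces our sampling model, with the column order opposite to the row order. With about $n^{1/3}$ games per player, the mean squared error per entry is $n^{-1/4}$ in \cite{MPW} and $n^{-5/18}$ in \cite{PCV24}. Theorem \ref{thm:main} gives the optimal $n^{-1/3}$, all up to logarithms.

The second example shows why rare rows need so much care. Take a square block equal to $1$ on a fraction $\rho\ll1$ of its rows and of its columns, and to $0$ elsewhere. Its entries have variance about $\rho^2$, while its row means have variance only about $\rho^3$. The squared range of the row means is $\rho^2$, in agreement with Lemma \ref{lem:block}. Thus it would not suffice to make the profiles in a cell close on average. Theorem \ref{thm:few} supplies the required control of their range.

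\section{Concluding remarks}\label{sec:end}

We have shown that SST matrices, and more generally permuted bi-isotonic matrices, can be estimated in polynomial time at the minimax rate, up to logarithms, from at most $n^{4/11}$ observations per row. No polynomial gap between the statistical and the computational rate exists in this range.

Sparsity helps because the profiles have at most $N$ coordinates, while a cell contains at least $n/N$ nodes. The similarity matrices can then be estimated accurately, although each profile is very noisy. The exponent $4/11$ comes from the first inequality in \eqref{eq:m} below. We have not tried to optimise the logarithmic factor, and the algorithm is not meant for practical use in its present form. Finding the largest range of $\lambda$ in which the minimax rate is efficiently attainable is a natural next question.

\appendix
\section{Roles and Profiles}

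\subsection{Proof of Lemma \ref{lem:block}}

The block minus its mean is the orthogonal sum of a row effect, a column effect and a doubly centred part. Put $\alpha_{ij}=|M_{ij}-M_{aj}|\le1$. Since the mean minimises squared deviations, the row effect has squared norm at most
\[
\frac1{|Q|}\sum_{i\in P}\Big(\sum_{j\in Q}\alpha_{ij}\Big)^2\le\frac{|P|}{|Q|}A^2+E .
\]
The column effect is bounded in the same way.

Let $i,i'\in P$ and $j,j'\in Q$ be independent and uniform, and set
\[
D=M_{ij}-M_{i'j}-M_{ij'}+M_{i'j'}.
\]
The doubly centred part has squared norm $|P||Q|\,\E D^2/4$. As $D$ is a difference of two increments of the same sign, $|D|\le1$. Let $\bar\alpha_j=\max_{h\in P_0}\alpha_{hj}$. This is at most the difference between the top and bottom rows of $P_0$ in column $j$, so $\sum_j\bar\alpha_j\le A$.

Bounding $|D|$ by its four terms $\alpha$ gives $|D|\le p+e$. Here $p=2(\bar\alpha_j+\bar\alpha_{j'})$, and $e$ collects the terms whose row is outside $P_0$. We have $\E p\le4A/|Q|$ and $\E e=4E/(|P||Q|)$. Symmetrically $|D|\le p'+e'$, where $p'$ depends only on $i,i'$. Therefore
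\[
D^2\le\min\{1,p\}|D|+e\le pp'+e'+e .
\]
Since $p$ and $p'$ are independent, the doubly centred part contributes at most $4AA'+E+E'$. We conclude with $2AA'\le A^2|P|/|Q|+A'^2|Q|/|P|$. \qed

\subsection{Proof of Lemma \ref{lem:noise}}

For a unit vector $w$ and $j\in Q$, put $a_j=w_Q/\sqrt{\mu|Q|}$. Then $|a_j|\le1$ and $\mu\sum_ja_j^2=1$. Let $\zeta_j$ be distributed as an observation of the entry $(i,j)$. The variable $k^2\langle w,\xi_i\rangle$ is a centred compound Poisson sum, so
\[
\log\E e^{k^2\langle w,\xi_i\rangle}=\mu\sum_j\E\big[e^{a_j\zeta_j}-1-a_j\zeta_j\big]\le\max_j\E\,\zeta_j^2e^{|\zeta_j|}\le C .
\]
Similarly $\langle w,\xi_i\rangle$ has variance at most $Ck^{-4}\le1$. Markov's inequality gives $\mathbb P(|\langle w,\xi_i\rangle|>1)\le2e^{C-k^2}$. Applying this to the $q$ right singular vectors of $B$ proves $\|B\xi_i\|\le\|B\|_F$ w.o.p. For the normalised sum over $J$, repeat the computation with coefficients $a_j/\sqrt{|J|}$. \qed

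\section{Spectral Bounds}

\subsection{Proof of Lemma \ref{lem:conc}}

(a) Lemma \ref{lem:noise} with $B=I$ gives $\|c-\bar\theta\|\le\sqrt{q/g}\le1$. In particular $\|x_i\|\le2\sqrt N$. For the second claim, apply \eqref{eq:bern} to the matrices having a single non-zero row $\xi_i^T$, with $R=\sqrt N$ and $\sigma^2=|H|+N$.

(b) Regard $\tr W_l$ as a function of one argument $x$, the others being fixed. By \eqref{eq:rec} it is a positive linear functional of $xx^T+k^4I$. It therefore equals $\|Bx\|^2+k^4\|B\|_F^2$ for some matrix $B$. By Lemma \ref{lem:noise}, replacing $x_i$ with a fresh copy changes its square root by at most $\|B\|_F$, that is, by a factor between $1-k^{-2}$ and $1+k^{-2}$. Replacing the $l\le k$ arguments one at a time gives, w.o.p.,
\begin{equation}\label{eq:trace}
\tfrac12\tr W_l(x_i)\le\tr W_l(\wh x_i^1,\dots,\wh x_i^l)\le2\tr W_l(x_i).
\end{equation}
Rows in $J_l$ thus have $\tr W_l(x_i)\le4r$. A row removed at step $l$ has $\tr W_l(x_i)>r$, hence $\|W_l(x_i)\|>1$. By \eqref{eq:W}, this forces $\|x_i\|^2>k^{16}-k^4$.

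(c) Condition on the past, and let $i\in J_{l-1}$. Multilinearity gives $\E z_iz_i'^T=\psi_l(x_i)\psi_l(x_i)^T$. By \eqref{eq:W}, \eqref{eq:trace} and $\|\wh x_i\|\le3\sqrt N$, we have $\|z_i\|^2\le72rN$ w.o.p. Since $\E\wh x_i\wh x_i^T\preceq x_ix_i^T+I$, we also have
\[
\E z_iz_i^T\preceq W_{l-1}(x_i)\otimes(x_ix_i^T+I),\qquad \E\|z_i\|^2\le20rN .
\]
Now apply \eqref{eq:bern} to $Z_i=z_iz_i'^T$, with $R=72rN$ and $\sigma^2=20rN\nu_l$. \qed

\subsection{Proof of Lemma \ref{lem:nosep}}

On one side of $a$, let $h$ be the $p$-th farthest row of $H$ in the hidden order. Applying $Y_H$ to the vector $y_h$ and using \eqref{eq:chain} gives $p\|y_h\|^2\le\|Y_H\|^2$. Summing over $p$ and over the two sides, we get $\|Y_H\|_F^2\le2(1+\ln n)\|Y_H\|^2\le2k\|Y_H\|^2$.

Suppose now that $u$ does not separate. The entries of $y_i$ all have the same sign. For $H=J,G$ we therefore have $|\langle w_H,y_i\rangle|\le3|\langle u,y_i\rangle|\le30L+3\|y_i\|/k$, and so
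\begin{equation}\label{eq:Yw}
\|Y_Hw_H\|\le30L\sqrt{|H|}+3\sqrt{2/k}\,\|Y_H\| .
\end{equation}

The matrix $Y_J^TY_J$ is entrywise non-negative, so it has a non-negative leading unit eigenvector $w$. The numbers $\langle w,x_i\rangle$ are monotone in $i$ and $a$ is central, so at least $g/4$ of them have modulus at least $|\langle w,x_a\rangle|$. Hence
\[
\|Y_J\|\le\|X_Jw\|+\sqrt g\,|\langle w,x_a\rangle|\le3\|X_J\|.
\]
Moreover $\|X_Jw_J\|\le\|Y_Jw_J\|+\sqrt g$, because $\|c-\bar\theta\|\le1$ and the mean minimises squared deviations. By Lemma \ref{lem:conc}(a) and \eqref{eq:Yw},
\[
\|X_J\|\le\|X_Jw_J\|+2\|\wh X_J-X_J\|\le31L\sqrt g+3\sqrt{2/k}\,\|Y_J\| .
\]
The last two displays give $\|Y_J\|\le100L\sqrt g$. Consequently $\|x_a\|\le1+\|Y_J\|/\sqrt g\le101L$.

For the flagged rows we now have $\|\wh X_G-Y_G\|\le102L\sqrt{|G|+N}$. Combining \eqref{eq:Yw} with
\[
\|Y_G\|\le\|Y_Gw_G\|+2\|\wh X_G-Y_G\|
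\]
gives $\|Y_G\|\le CL\sqrt{|G|+N}$. By the first part of the lemma and the bound on $x_a$, it follows that $\|X_G\|_F^2\le k^{14}(|G|+N)$. On the other hand, Lemma \ref{lem:conc}(b) gives $\|X_G\|_F^2\ge k^{16}|G|/2$. Thus $|G|\le N$, and the claim follows. \qed

\subsection{Proof of Theorem \ref{thm:few}}

Set
\[
t_1=k^{13},\qquad \Lambda=\sum_{i\in J:\,\|x_i\|>t_1}\|x_i\|^2,\qquad m=k^{30}\Big(\frac nN+\frac g{\sqrt N}\Big).
\]
Since $\|x_a\|\le101L$, each row counted in the theorem contributes at least $k^{26}$ to $\Lambda$. It suffices to prove $\Lambda\le m$, so suppose that $\Lambda>m$. We have $m^2\ge k^{60}gnN^{-3/2}$, $r\le5N^{1/4}$ and $n\ge N^{11/4}$. Therefore
\begin{equation}\label{eq:m}
\sqrt{rNg}\le Ck^{-30}\Lambda,\qquad r^2N\le Ck^{-30}\Lambda,\qquad g/\sqrt N\le k^{-30}\Lambda .
\end{equation}

Define $t_{l+1}=4^{-1/l}t_l$ and $\gamma_l=(\beta t_l)^{2l-2}$. For $l\le k$ we have $t_l\ge4^{-1-\ln k}t_1\ge k^{11}$, and hence $\gamma_l\ge k^{6(l-1)}$. Let
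\[
H_l=\{i\in J_k:\|x_i\|>t_l\},\qquad B_l=\sum_{i\in H_l}\psi_l(x_i)\psi_l(x_i)^T .
\]
We prove by induction that
\begin{equation}\label{eq:growth}
\|B_l\|\ge\gamma_l\Lambda/(8k),\qquad l=1,\dots,k .
\end{equation}
This is a contradiction. Indeed $\gamma_k$ is superpolynomial in $n$, whereas $\|B_k\|\le16rNg$ by \eqref{eq:W} and Lemma \ref{lem:conc}(b).

\emph{The case $l=1$.} By Lemma \ref{lem:nosep}, $\|X_{H_1}\|_F^2\ge\Lambda-2k^{14}N\ge\Lambda/2$, and $\|X_{H_1}-Y_{H_1}\|_F\le101k^{-7}\|X_{H_1}\|_F$. The first part of that lemma then gives
\[
\|B_1\|=\|X_{H_1}\|^2\ge\|X_{H_1}\|_F^2/(4k)\ge\Lambda/(8k).
\]

\emph{Truncation.} Assume \eqref{eq:growth} for some $l<k$. The matrix $S_l-B_l$ is the sum of three terms.

The first is $S_l-T_l$. To bound $\nu_l$, use \eqref{eq:W} for the rows with $\|x_i\|\le t_1$ and Lemma \ref{lem:conc}(b) for the others:
\[
\nu_l\le2k^{26}g\,(2k^{10})^{l-1}+8r\Lambda\le\gamma_l^2(2k^{26}g+8r\Lambda).
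\]
Lemma \ref{lem:conc}(c) and \eqref{eq:m} give $\|S_l-T_l\|\le Ck^{-14}\gamma_l\Lambda$.

The second is the contribution to $T_l$ of the rows in $J_{l-1}\cap G$. Its trace is at most $4r\|X_G\|_F^2\le Ck^{-16}\Lambda$.

The third is the contribution of the rows in $J_k\setminus H_l$. By Lemma \ref{lem:rank} and \eqref{eq:m}, it is within $8k^{-2}\gamma_l\Lambda$ of a positive semi-definite matrix of rank less than $r$.

Lemma \ref{lem:keep} therefore applies with $\eta=9k^{-2}\gamma_l\Lambda\le\|B_l\|/4$. As $F_l=\beta U_l^T\psi_l$, we obtain a unit vector $v$ such that
\begin{equation}\label{eq:v}
\sum_{i\in H_l}\langle v,F_l(x_i)\rangle^2\ge\beta^2\|B_l\|/4 .
\end{equation}

\emph{Extension.} The rows on one side of $a$ carry at least half of the sum in \eqref{eq:v}. Let $h$ be the row of $H_l$ on that side which is nearest to $a$ in the hidden order, and put $w=y_h/\|y_h\|$. For every row $i\in H_l$ on that side, \eqref{eq:chain} gives
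\[
\langle w,x_i\rangle\ge\|y_h\|-\|x_a\|\ge t_l-2\|x_a\|\ge t_l/\sqrt2 .
\]
Since $H_l\subseteq H_{l+1}$, evaluating the quadratic form of $B_{l+1}$ at $v\otimes w$ gives $\|B_{l+1}\|\ge(\beta t_l)^2\|B_l\|/16$. By the choice of $t_{l+1}$ we have $\gamma_{l+1}=(\beta t_l)^2\gamma_l/16$, which completes the induction. \qed

\section{Estimation Error}

\subsection{Proof of Lemma \ref{lem:settled}}

If the parent cell $P$ has fewer than $4/\mu$ rows, take any $a$ and $P_0=\{a\}$. Otherwise Algorithm 2 completed its loop, and the final set $J^*$ has more than $|P|/2$ rows. Let $a$ be a median of $J^*$ in the hidden order. Then $a$ is central in $J$ at every iteration. Moreover, every row $h$ that stays in $J$ after an iteration satisfies
\begin{equation}\label{eq:stay}
|\langle u,y_h\rangle|\le4L+2\le5L .
\end{equation}

Suppose that $u$ separates at $a$ through a row $i>a$, and let $h$ be the top row of $J$ after that iteration. By \eqref{eq:stay}, $\langle u,y_h\rangle\le\langle u,y_i\rangle/2$. Hence $a\le h<i$ and $\|\theta_i-\theta_h\|\ge\|y_i\|/(2k)$. From \eqref{eq:chain},
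\[
\|y_h\|^2\le\Big(1-\frac1{4k^2}\Big)\|y_i\|^2 .
\]
The squared distance from $\theta_a$ to the top profile of $J$ thus shrinks by this factor. It starts at no more than $N$, never increases, and is at least $1$ whenever such a separation occurs. So there are at most $1+4k^2\ln N$ separations from above, and likewise from below.

As there are $k^4$ iterations, one of them has no separation. Let $P_0=\{i\in J^*:\|y_i\|\le2k^{13}\}$. Theorem \ref{thm:few}, applied to that iteration, gives
\[
|J^*\setminus P_0|\le k^4/\mu+2k^4|P'|/\sqrt N .
\]
For $i\in J^*$, the bound \eqref{eq:stay} and $w_0\le3u$ give
\[
\|M_i-M_a\|_1=k^2\sqrt{n/\mu}\,|\langle w_0,y_i\rangle|\le15k^8n/\sqrt N .
\]
This distance is also at most $\len(P')$ for every $i\in P'$, and $|P'\setminus J^*|\le2/\mu$. The required sum is therefore at most $(k^4+2)\len(P')/\mu+30k^{12}|P'|/\mu$. \qed

\subsection{Proof of Lemma \ref{lem:len}}

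Consider one call of Algorithm 2. A \emph{gap} of $P$ is a pair $h<h'$ of rows that are consecutive in $P$, and its weight is $\|M_{h'}-M_h\|_1$. By monotonicity, the length of a subset of $P$ is the total weight of the gaps that have rows of the subset on both sides.

Label the rows $-1$, $0$ or $1$ according to whether they end in $P^-$, $J$ or $P^+$. Each new cell is a union of classes with consecutive labels. If two new cells both straddle the gap $(h,h')$, there are therefore rows $i\le h<i'$ such that $i$ has a larger label than $i'$.

Consider the first iteration that removes one of these two rows from $J$. Either $i$ is moved up and $i'$ is not, or $i'$ is moved down and $i$ is not. In both cases one of the thresholds $s\pm\tau$ lies between the score of $i'$ and the larger score of $i$. On $\mathcal E$, that threshold is within $1$ of $\langle u,\theta_h\rangle$, because $u$ is non-negative.

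In any given iteration, a threshold falls this close with conditional probability at most $4/L$. There are at most $k^4$ iterations and three new cells. If $\mathcal L_t$ is the expected total length after round $t$, we obtain
\[
\mathcal L_{t+1}\le(1+8k^{-2})\mathcal L_t+n^2\,\mathbb P(\mathcal E^c).
\]
Since $\mathcal L_0\le n$ and there are $5k$ rounds, $\mathcal L_t\le2n$ throughout. \qed

\end{document}
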